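\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{fullpage}

\newtheorem{Equation}{}[section]
\newtheorem{theorem}[Equation]{Theorem}
\newtheorem{proposition}[Equation]{Proposition}
\newtheorem{lemma}[Equation]{Lemma}
\newtheorem{corollary}[Equation]{Corollary}
\newtheorem{remark}[Equation]{Remark}

\def\Ind{\operatorname{Ind}}
\def\Int{\operatorname{int}}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\maF{{\mathcal F}}
\def\maJ{{\mathcal J}}
\def\maK{{\mathcal K}}
\def\what{\widehat}
\def\pa{\partial}
\def\ep{\epsilon}

\begin{document}

\title{Vanishing cycles and the maximal assembly map of foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the strong Novikov conjecture for foliations is false even for the maximal $C^*$-algebra of the monodromy groupoid. Every transversely oriented foliation of a closed manifold, of dimension $p\geq 6$ and codimension $0<q<p$, is homotopic as a plane field to a foliation whose maximal Baum-Connes map has a kernel of infinite rank. Such foliations exist in particular on all odd spheres of dimension at least seven. We also construct a real analytic codimension one foliation, with torsion free leaf groups, whose leafwise Dirac and signature operators have zero maximal index although a higher $\what A$-genus and a higher signature are nonzero. The failure comes from a compact leaf whose vanishing cycles contain a normal Kazhdan subgroup, so the monodromy groupoids are not Hausdorff.
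\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Index theory on a foliated manifold $(M,\maF)$ is organized by the assembly map of Baum and Connes \cite{BC00}. Let $G$ be the monodromy groupoid of $\maF$ and $C^*G$ its maximal $C^*$-algebra. The map
$$
\mu\;:\;K_{*,\tau}(BG)\longrightarrow K_*(C^*G)
$$
sends the symbol of a leafwise elliptic operator to its index. Indices taken in the holonomy groupoid, or in a reduced completion, are images of this one \cite{CM01}. The transverse $L^2$-signature of Benameur and Heitsch \cite{BH1} is a morphism on $K_0(C^*G)$, and their Atiyah theorem for Riemannian foliations holds on the range of $\mu$ \cite{BH2}. So one wants to know how well $K_*(C^*G)$ reflects the topology of $BG$.

\medskip

Property (T) prevents $\mu$ from being onto in general. The part of the Baum-Connes conjecture which matters for topology is the rational injectivity of $\mu$. This is the {\em strong Novikov conjecture for foliations}, the analytic route to the leafwise homotopy invariance of the higher signatures \cite{BC85}. Injectivity in the reduced algebra is known to fail. Higson, Lafforgue and Skandalis showed this for non-Hausdorff holonomy groupoids \cite{HLS}, and a torsion free group counterexample was recently given in \cite{OAI1}. Both rest on the failure of exactness of the reduced completion, and the maximal completion is exact. For instance, the groups used in \cite{Yu} to violate the reduced conjecture have injective maximal assembly maps. Positive results in the maximal setting include those of Hanke and Schick for classes of degree at most two on groups \cite{HaS}, and of Su and Yi for enlargeable foliations \cite{SY}. The closest negative result known to us concerns coarse assembly for a disjoint union of finite graphs \cite{OAI2}.

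\medskip

In this paper we show that maximal injectivity fails for smooth foliations of closed manifolds, and that the failure can be produced by a local modification of a given foliation.

\medskip

{\bf Theorem \ref{Main}.}
{\em Let $\maF_0$ be a transversely oriented foliation of a closed manifold $M$, of dimension $p\geq 6$ and codimension $q$, with $0<q<p$. Then $M$ carries a foliation $\maF$, with $T\maF$ homotopic to $T\maF_0$, such that the kernel of $\mu: K_{*,\tau}(BG)\to K_*(C^*G)$ has infinite rank.}

\medskip

In codimension one, Thurston's existence theorem then gives a counterexample on every closed manifold of dimension at least seven with zero Euler characteristic, for instance on $S^7$. The classes which we kill come from the third homology of the fundamental group of a leaf. This is the first degree not covered, for groups, by \cite{HaS}.

\medskip

The kernel can also contain the classes of the basic geometric operators of the foliation.

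\medskip

{\bf Theorem \ref{Double}.}
{\em For each even $p\geq 6$ there is a closed manifold $M$ of dimension $p+1$ with a real analytic, transversely affine, codimension one spin foliation $\maF$, whose leaves have torsion free fundamental groups, such that
\begin{enumerate}
\item the leafwise Dirac and signature operators have zero index in $K_0(C^*G)$;
\item if $c:M\to BG$ is the classifying map, then for some $u\in H^{p+1}(BG;\Q)$,
$$
\langle \what A(T\maF)\cup c^*u,[M]\rangle\;=\;\langle L(T\maF)\cup c^*u,[M]\rangle\;=\;1 .
$$
\end{enumerate}}

\medskip

The mechanism is as follows. A loop in a compact leaf may become null-homotopic in the leaves on one side of it. Suppose that the fundamental group $\Lambda$ of a hypersurface of the leaf is replaced in this way by $Q=\Lambda/N$, where $N$ has property (T). Then $C^*Q$ is a direct summand of $C^*\Lambda$, so every $K$-theory class of $C^*Q$ can be pushed onto the compact leaf and across it. A homology class of $Q$ can only be pushed across if it lifts to $\Lambda$. A Rips construction with Kazhdan kernel \cite{OW,BO} supplies many classes which do not lift. To prove Theorem \ref{Main}, we realize $\Lambda\to Q$ by a domain in a disc and turbulize along its boundary.

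The idea of using a spectral gap to separate a leaf from its neighbours is due to \cite{HLS}. The algebra which appears near the compact leaf is of the mapping cone type used in relative higher index theory \cite{CWY}. The surgery in Appendix \ref{Domains} is a form of Kervaire's plus construction \cite{K69}.

\medskip

Our monodromy groupoids are not Hausdorff, and this is essential to the method. The results show that the Hausdorff hypothesis, often made for convenience as in \cite{BH1}, affects the answer. We do not decide the Hausdorff case, which contains the maximal strong Novikov conjecture for finitely presented groups. Nor do we settle the rationality conjecture of \cite{BH1}, or contradict the homotopy invariance of the higher signatures. What Theorem \ref{Double} shows about the latter is that some higher signatures cannot be recovered from the $C^*$-index.

\section{Notations and preliminaries}

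\subsection{Groupoids and their algebras}

Foliations are smooth and transversely oriented, of dimension $p$ and codimension $q$. The monodromy groupoid $G$ consists of the homotopy classes, with fixed end points, of leafwise paths. Following Connes \cite{C82}, $C_c(G)$ is spanned by the continuous functions with compact support in a Hausdorff open subset, extended by zero. The algebra $C^*G$ is the enveloping $C^*$-algebra of the $L^1$-completion of $C_c(G)$, and $C^*_rG$ is the reduced algebra. For a group $\Lambda$, $C^*\Lambda$ is also the maximal algebra. We use three standard facts.
\begin{itemize}
\item[(C1)] Let $\varphi:H\to H'$ be a groupoid homomorphism which is a local diffeomorphism, is injective on units and respects the Haar systems. Summation along the fibers of $\varphi$ is a $*$-homomorphism which contracts the $L^1$-norms. So it defines $\varphi_*:C^*H\to C^*H'$.
\item[(C2)] For an open saturated set $U$ with complement $Z$, the sequence $0\to C^*G_U\to C^*G\to C^*G_Z\to 0$ is exact \cite{HS87,R91}.
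\item[(C3)] For a transversal $T$, the groupoid $G_T^T$ is \'etale and equivalent to the restriction of $G$ to the saturation of $T$. This gives a map $K_*(C^*G_T^T)\to K_*(C^*G)$, and likewise for the reduced algebras \cite{HS83,MW}.
\end{itemize}

\subsection{The assembly map}

Let $\tau$ be the bundle over $BG$ defined by the normal bundle of $\maF$, and $K_{*,\tau}(BG)$ the $\tau$-twisted $K$-homology with compact supports. The Chern character identifies $K_{*,\tau}(BG)\otimes\Q$ with $H_*(BG;\Q)$, compatibly with inclusions of open subgroupoids. When $\tau$ is trivialized, $K_{j,\tau}(BG)=K_{j+q}(BG)$. The map $\mu$ is defined for every groupoid integrating $\maF$ and has the following properties \cite{BC00,CS,HS87}.
\begin{itemize}
\item[(A1)] Suppose that $M$ is closed, $T\maF$ is spin and $q=1$. Let $c:M\to BG$ be the classifying map and $D_E$ the leafwise Dirac operator twisted by a bundle $E$. Then $\mu(c_*[M,E])=\Ind_G(D_E)$.
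\item[(A2)] The map $\mu$ is compatible with equivalences and with inclusions of open subgroupoids. In particular, let $T\simeq\R^q$ be a transversal such that a trivial bundle of groups $T\times Q$ is an open subgroupoid of $G_T^T$. Then $K_{j+q}(BQ)\to K_{j,\tau}(BG)\to K_j(C^*G)$ is the composition
$$
K_{j+q}(BQ)\longrightarrow K_{j+q}(C^*Q)\simeq K_j(C_0(T)\otimes C^*Q)\longrightarrow K_j(C^*G),
$$
where the first map is the assembly map of $Q$.
\end{itemize}
To identify $BG$ we use Haefliger's criterion \cite[\S 3]{H84}. A principal bundle for an \'etale groupoid is universal if its map to the unit space is a submersion with contractible fibers. Apply this to the space of homotopy classes of leafwise paths starting on a complete transversal. The fibers are then the universal covers of the leaves, and we get
\begin{itemize}
\item[(A3)] A foliated space with aspherical leaves is a classifying space for its monodromy groupoid. The leaves may be CW complexes.
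\end{itemize}

\subsection{Kazhdan kernels}

If $N$ has property (T), there is a projection $p_N\in C^*N$ which acts in every unitary representation as the projection onto the invariant vectors \cite{AW}.

\begin{lemma}\label{Split}
Let $\rho:\Lambda\to Q$ be a surjection whose kernel $N$ has property (T). Then $p_N$ is central in $C^*\Lambda$, and $\rho$ restricts to an isomorphism $p_NC^*\Lambda\to C^*Q$. Its inverse $s:C^*Q\to C^*\Lambda$ commutes with the augmentations.
\end{lemma}

\begin{proof}
As $N$ is normal, its invariant vectors form a subrepresentation of any representation of $\Lambda$. So $p_N$ is central. The unital representations of $p_NC^*\Lambda$ are the representations of $\Lambda$ which are trivial on $N$, that is those of $Q$. The trivial representation is one of them.
\end{proof}

We need two forms of the Rips construction. Let $Q$ be any finitely presented group.
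\begin{itemize}
\item[(R1)] (Ollivier-Wise \cite{OW}) There is an extension $1\to N\to\Lambda\to Q\to 1$ in which $N$ has property (T) and $\Lambda$ is finitely presented, torsion free and of cohomological dimension at most two.
\item[(R2)] (Belegradek-Osin \cite{BO}) For any non-elementary hyperbolic group $H$, there is an extension $1\to N\to\Lambda\to Q\to 1$ in which $\Lambda$ is hyperbolic and $N$ is a quotient of $H$.
\end{itemize}

\begin{lemma}\label{Groups}
There is an extension $1\to N\to\Lambda\to Q\to1$ with $\Lambda$ and $Q$ finitely presented and non-amenable, $N$ perfect with property (T), and
$$
\dim H_3(\Lambda;\Q)<\infty,\qquad \dim H_3(Q;\Q)=\infty .
$$
\end{lemma}

\begin{proof}
Let $Q$ be the kernel of the map from the product of three free groups of rank two to $\Z$ which sends each generator to $1$. This is Stallings' group, and it is finitely presented \cite{St}. It contains a non-abelian free group. Set $R=\Q[t,t^{-1}]$. By Shapiro's lemma, $H_*(Q;\Q)$ is the homology of the tensor cube over $R$ of the complex $R^2\to R$, $(a,b)\mapsto (t-1)(a+b)$. Hence $H_3(Q;\Q)\simeq R$.

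Two torsion free non-elementary hyperbolic groups have a common non-elementary hyperbolic quotient \cite{Ol}. Take for $H$ such a quotient of a torsion free cocompact lattice in $Sp(2,1)$ and of the fundamental group of a hyperbolic integral homology $3$-sphere. Then $H$ is perfect and has property (T), and so do its quotients. Now apply (R2). A hyperbolic group is finitely presented and has finite dimensional rational homology in each degree.
\end{proof}

\section{The NCG of a turbulized hypersurface}\label{Turb}

\subsection{The foliation of a function}

Let $W$ be a $p$-manifold and $f:W\to\R$ a smooth function having $0$ as a regular value. On $W\times S^1$, with $S^1=\R/\Z$, set
$$
\omega_f\;=\;df-f\,d\theta .
$$
This form is nowhere zero, and $d\omega_f=d\theta\wedge\omega_f$. So it defines a codimension one foliation $\maF_f$. Its lift to $W\times\R$ is given by the submersion
$$
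\phi(w,\theta)\;=\;f(w)e^{-\theta},
$$
which the deck transformations multiply by powers of $e$. Thus $\maF_f$ is transversely affine. For a smooth function $v$ on $W$, the map $(w,\theta)\mapsto(w,\theta+v(w))$ takes $\maF_f$ to $\maF_{e^vf}$.

For the rest of this section we assume that $\Sigma=f^{-1}(0)$ is compact and connected, and that the sets $W_\pm=\{\pm f>0\}$ are connected. Write
$$
\Lambda=\pi_1\Sigma,\qquad Q_\pm=\pi_1W_\pm,\qquad \rho_\pm:\Lambda\to Q_\pm
$$
for the fundamental groups and the maps obtained by pushing loops off $\Sigma$. There is a compact leaf $L_0=\Sigma\times S^1$. Every other leaf is the graph of some $\log(f/a)$ over $W_+$ or $W_-$, and so is diffeomorphic to $W_\pm$. Multiplying $f$ by a positive function, we may assume that $f=\pm1$ outside a bicollar $\Sigma\times[-1,1]$, and that $f(\sigma,t)=\beta(t)$ on it. Here $\beta$ is a homeomorphism of $[-1,1]$ with $\beta(t)=t$ on an interval $I=(-\ep,\ep)$. Let $G$ be the monodromy groupoid of $\maF_f$.

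\subsection{The classifying space}

Form the double mapping cylinder
$$
Y\;=\;BQ_-\;\cup_{\rho_-}\;\big(B\Lambda\times[-1,1]\big)\;\cup_{\rho_+}\;BQ_+ .
$$
Let $f':Y\to[-1,1]$ be the cylinder coordinate. Choose $h_0:\Sigma\to B\Lambda$ inducing the identity on $\pi_1$, and set $h(\sigma,t)=(h_0(\sigma),\beta(t))$ on the bicollar. Since the $BQ_\pm$ are aspherical, $h$ extends to a map $h:W\to Y$ with $f'\circ h=f$ which induces the identity on $Q_\pm$.

\begin{proposition}\label{BG}
$Y\times S^1$ is a model for $BG$, and the classifying map of $\maF_f$ is $h\times\operatorname{id}$.
\end{proposition}

\begin{proof}
The level sets of $\phi'(y,\theta)=f'(y)e^{-\theta}$ make $Y\times S^1$ a foliated space. Indeed, $(y,\theta)\mapsto(y,\phi')$ is a local product chart where $f'\neq0$, and $(b,t,\theta)\mapsto(b,\theta,te^{-\theta})$ is one near $f'=0$. The leaves are $B\Lambda\times S^1$ and copies of $\{\pm f'>0\}\simeq BQ_\pm$. They are aspherical, so (A3) applies.

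The map $h\times\operatorname{id}$ takes $\phi'$ back to $\phi$. It is a bijection on the sets of leaves, and an isomorphism on the fundamental group of each leaf. It maps the complete transversal $\{\sigma_0\}\times I\times\{0\}$ homeomorphically onto a complete transversal. Therefore it induces an isomorphism between the two monodromy groupoids reduced to these transversals.
\end{proof}

\subsection{The maximal algebra near the compact leaf}

We identify $I$ with the transversal just used, and set $I_+=(0,\ep)$ and $I_-=(-\ep,0)$. Each hypersurface $\Sigma\times\{t\}\times\{0\}$, for $t\in I$, lies in a leaf. Pushing loops of $\Sigma$ to these hypersurfaces defines a homomorphism
$$
\kappa\;:\;I\times\Lambda\longrightarrow G_I^I,
$$
which is a local diffeomorphism and the identity on units. Over $I_\pm$ it is the map $\rho_\pm$ followed by the inclusion of the open subgroupoid $I_\pm\times Q_\pm$. By (C1) we get $*$-homomorphisms
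$$
\Phi:C_0(I)\otimes C^*\Lambda\longrightarrow C^*G_I^I\quad\text{ and }\quad\Phi_\pm:C_0(I_\pm)\otimes C^*Q_\pm\longrightarrow C^*G_I^I,
$$
which satisfy
\begin{equation}\label{Compatible}
\Phi(\varphi\otimes a)\;=\;\Phi_\pm(\varphi\otimes\rho_\pm(a)),\qquad\varphi\in C_0(I_\pm),\ a\in C^*\Lambda .
\end{equation}

\begin{proposition}\label{Cone}
Assume that $Q_-$ is trivial, and that $\rho_+$ is onto with a kernel having property (T). Let $\maJ\subset C^*Q_+$ be the augmentation ideal. Then the restriction of $\Phi_+$ to $C_0(I_+)\otimes\maJ$ factors through the contractible algebra $C_0([0,\ep))\otimes\maJ$.
\end{proposition}

\begin{proof}
Let $s:C^*Q_+\to C^*\Lambda$ be given by Lemma \ref{Split}, and set
$$
\Psi\;=\;\Phi\circ(\operatorname{id}\otimes s)\;:\;C_0(I)\otimes\maJ\longrightarrow C^*G_I^I .
$$
The map $\rho_-$ is the augmentation of $C^*\Lambda$, so it vanishes on $s(\maJ)$. By \eqref{Compatible}, $\Psi$ vanishes on the ideal $C_0(I_-)\otimes\maJ$. Hence $\Psi$ descends to the quotient $C_0([0,\ep))\otimes\maJ$. Since $\rho_+\circ s$ is the identity, \eqref{Compatible} also shows that $\Psi=\Phi_+$ on $C_0(I_+)\otimes\maJ$.
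\end{proof}

\section{The kernel of the maximal assembly map}

\subsection{A model in a disc}\label{Model}

Fix $p\geq6$ and the extension $1\to N\to\Lambda\to Q\to1$ of Lemma \ref{Groups}. Let $D_1\subset D_2$ be concentric closed discs in $\R^p$. By Proposition \ref{Domain} of the Appendix, there is a compact connected domain $F\subset\Int D_1$, with connected boundary $\Sigma$, such that
\begin{itemize}
\item the map $\pi_1\Sigma\to\pi_1F$ is $\Lambda\to Q$;
\item $\Int D_1\smallsetminus F$ is simply connected.
\end{itemize}
Let $A$ be the union of $D_1\smallsetminus\Int F$ with finitely many disjoint compact domains in $\Int D_2\smallsetminus D_1$, each a ball or a regular neighbourhood of a figure eight. These have Euler characteristics $1$ and $-1$, so we may arrange that $\chi(A)=0$. Choose a smooth function $f$ on $D_2$, having $0$ as a regular value, such that
$$
\{f\leq0\}=A,\qquad f=1\ \text{ near }\pa D_2,\qquad f\ \text{ is a Morse function on }A .
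$$
Near the boundary of $D_2\times S^1$, the leaves of $\maF_f$ are the slices $\theta=\text{constant}$.

\begin{lemma}\label{Homotopy}
The form $\omega_f$ is homotopic to $-d\theta$ through nowhere zero forms, relative to a neighbourhood of $\pa D_2\times S^1$.
\end{lemma}

\begin{proof}
The normalized vector $(df,-f)$ is a map $D_2\to S^p$, equal to $(0,-1)$ near $\pa D_2$. The preimage of $(0,1)$ is the set of critical points of $f$ in $A$. Up to a global sign, the local degree at a critical point of index $i$ is $(-1)^i$. So the degree is $\pm\chi(A)=0$, and Hopf's theorem gives the homotopy.
\end{proof}

The open set $\Int D_1\times S^1$ is saturated, being bounded by the compact leaf $\pa D_1\times S^1$. On it we are in the situation of Section \ref{Turb}, with $W=\Int D_1$, $Q_+=Q$ and $Q_-$ trivial.

\subsection{Insertion in a foliated manifold}

Let $Z$ be a point if $q=1$, and $Z=S^{q-1}$ if $q\geq2$.

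\begin{lemma}\label{Transversal}
Let $\maF_0$ be a foliation of a closed manifold $M$, with $p\geq 2$ and $0<q<p$. There is a foliation $\maF_1$, with $T\maF_1$ homotopic to $T\maF_0$, and an embedding $D_2\times S^1\times Z\subset M$ on which the leaves of $\maF_1$ are the slices $D_2\times\{\text{point}\}$. If $q=1$, we may take $\maF_1=\maF_0$.
\end{lemma}

\begin{proof}
If $q=1$, compactness gives a closed transversal. If its normal bundle is not orientable, replace it by an embedded perturbation of the curve which runs over it twice. A thin tubular neighbourhood, with fibers in the leaves, has the required form.

Let $q\geq2$. Take a foliation chart $B\simeq\R^p\times\R^q$, in which the normal bundle of $\maF_0$ is framed. Embed the parallelizable manifold $T=S^1\times S^{q-1}$ as a hypersurface of $\R^{q+1}\subset B$. It has a tubular neighbourhood diffeomorphic to $D_2\times T$. Foliate this by the discs, and frame the normal bundle by a parallelization of $T$. We obtain a framed Haefliger structure and a field of $q$-coframes on $D_2\times T$, that is a map
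$$
D_2\times T\longrightarrow B\overline\Gamma_q\times V_{p+q,q}.
$$
The space $B\overline\Gamma_q$ is $q$-connected \cite{H71}, and the Stiefel manifold $V_{p+q,q}$ is $(p-1)$-connected. As $\dim T=q<p$, this map is homotopic to the one defined by $\maF_0$.

By homotopy extension, we get a plane field on $M$ homotopic to $T\maF_0$, and a Haefliger structure with the same normal bundle, which near $D_2\times T$ both come from the foliation by discs. In codimension at least two, Thurston's theorem \cite{T74} deforms such a pair to a foliation, relative to a compact set near which it already is one. This gives $\maF_1$.
\end{proof}

\begin{theorem}\label{Main}
Let $\maF_0$ be a transversely oriented foliation of a closed manifold $M$, of dimension $p\geq 6$ and codimension $q$, with $0<q<p$. Then $M$ carries a foliation $\maF$, with $T\maF$ homotopic to $T\maF_0$, such that the kernel of $\mu: K_{*,\tau}(BG)\to K_*(C^*G)$ has infinite rank.
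\end{theorem}

\begin{proof}
Take $\maF_1$ from Lemma \ref{Transversal}. On $D_2\times S^1\times Z$, replace it by the product of the foliation $\maF_f$ of \ref{Model} with the foliation of $Z$ by points. The result is a smooth foliation $\maF$ of $M$. By Lemma \ref{Homotopy}, $T\maF$ is homotopic to $T\maF_1$.

The open set
$$
U\;=\;\Int D_1\times S^1\times Z
$$
is saturated. So $G_U$ is the product of the monodromy groupoid of $(\Int D_1\times S^1,\maF_f)$ with the space $Z$. Choose a chart $\R^{q-1}\subset Z$. The bundle of groups $I_+\times\R^{q-1}\times Q$ is an open subgroupoid of the reduction of $G$ to the transversal $I\times\R^{q-1}$. It defines a map
$$
\iota\;:\;K_1(BQ)\longrightarrow K_{1-q,\tau}(BG).
$$
We show that $\mu\circ\iota=0$ and that the image of $\iota$ has infinite rank.

By (A2), $\mu\circ\iota$ factors through the map induced by $\Phi_+\otimes\operatorname{id}$ on
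$$
K_{1-q}\big(C_0(I_+\times\R^{q-1})\otimes C^*Q\big)\;\simeq\;K_1(C^*Q).
$$
The augmentation of $C^*Q$ is split and $K_1(\C)=0$, so $K_1(C^*Q)=K_1(\maJ)$. By Proposition \ref{Cone}, the restriction of $\Phi_+\otimes\operatorname{id}$ to $C_0(I_+\times\R^{q-1})\otimes\maJ$ factors through a contractible algebra. Hence $\mu\circ\iota=0$.

By the Chern character, it remains to show that $H_3(BQ;\Q)\to H_3(BG;\Q)$ has finite dimensional kernel. By Proposition \ref{BG}, $BG_U\simeq Y\times S^1\times Z$, where $Y$ is now the mapping cone of $B\Lambda\to BQ$. So the kernel of $H_3(BQ;\Q)\to H_3(BG_U;\Q)$ is the image of $H_3(\Lambda;\Q)$, which is finite dimensional.

Next, $U'=M\smallsetminus(F\times S^1\times Z)$ is open and saturated, and $M=U\cup U'$. Thus $BG$ is the union of the open subspaces $BG_U$ and $BG_{U'}$, with intersection $BG_{U\cap U'}$. On $U\cap U'$ the foliation is a fibration over $S^1\times Z$, with simply connected fiber $\Int D_1\smallsetminus F$. So $BG_{U\cap U'}\simeq S^1\times Z$. By the Mayer-Vietoris sequence, the kernel of $H_3(BG_U;\Q)\to H_3(BG;\Q)$ lies in the image of $H_3(S^1\times Z;\Q)$, which is also finite dimensional. Since $H_3(Q;\Q)$ is infinite dimensional, the proof is complete.
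\end{proof}

\begin{corollary}
On a closed manifold of dimension at least seven, every co-oriented hyperplane field is homotopic to a foliation whose maximal assembly map is not rationally injective. In particular, such foliations exist on every closed connected manifold of dimension at least seven with zero Euler characteristic.
\end{corollary}

\begin{proof}
Every hyperplane field is homotopic to a foliation \cite{T76}. Apply Theorem \ref{Main}.
\end{proof}

\subsection{The reduced algebra}

In the reduced algebra the same foliations also lose the class of a point of $BG$. This is the class on which Connes' transverse fundamental class \cite{C86} takes the value one. The argument is that of \cite{HLS}.

\begin{proposition}
For the foliation constructed in Theorem \ref{Main}, the Bott class of the transversal $I_-\times\R^{q-1}$ vanishes in $K_q(C^*_rG)$. Hence the transverse fundamental class of $BG$ is not computed by any additive map on $K_q(C^*_rG)$.
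\end{proposition}

\begin{proof}
It suffices to treat $q=1$ and tensor with $C_0(\R^{q-1})$. Let $b\in\C\Lambda$ be the average of a finite symmetric generating set. Since $\Lambda$ and $Q$ are not amenable, Kesten's theorem gives $\lambda<1$ bounding the norm of $b$ in both of their regular representations. Let $\psi$ be a continuous function on $[-1,1]$ with $\psi=0$ on $[-\lambda,\lambda]$ and $\psi(1)=1$.

A regular representation of $G_I^I$ is a direct sum of spaces indexed by points $t\in I$. On such a summand, $\Phi(\varphi\otimes a)$ acts as $\varphi(t)$ times the image of $a$ in a multiple of the regular representation of $\Lambda$, $Q$ or the trivial group, according as $t=0$, $t>0$ or $t<0$. So $\Phi(\varphi\otimes\psi(b))$ acts as $\varphi(t)$ when $t<0$, and as zero otherwise. Therefore $\varphi\mapsto\Phi(\varphi\otimes\psi(b))$ is a $*$-homomorphism into $C^*_rG_I^I$. It factors through the contractible algebra $C_0((-\ep,0])$, and it extends the inclusion of $C_0(I_-)$.
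\end{proof}

\section{The Dirac and signature operators of a double}

\subsection{The manifold}\label{Manifold}

Fix an even $p\geq6$ and let $Q=\Z^p$, so that $BQ$ is the torus $T^p$. Take $\rho:\Lambda\to Q$, with kernel $N$, from (R1). Let $V\subset\R^p$ be a smooth regular neighbourhood of a finite $2$-complex with fundamental group $\Lambda$, and let $\Sigma=\pa V$. By general position, $\Sigma$ is connected and $\pi_1\Sigma=\pi_1V=\Lambda$.

Map the connected sum $V\#T^p$ to $T^p$, by a map inducing $\rho$ on the first summand and by the identity on the second. The kernel of $\Lambda*Q\to Q$ is normally generated by finitely many elements. Kill them by spin surgeries on interior circles. We obtain a compact spin manifold $F$ with boundary $\Sigma$, for which $\pi_1\Sigma\to\pi_1F$ is $\rho$. The closed manifold $F\cup_\Sigma(-V)$ is bordant over $T^p$ to the connected sum of $T^p$ and the double of $V$. The double bounds $V\times[0,1]$ over $T^p$, so
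\begin{equation}\label{Degree}
F\cup_\Sigma(-V)\longrightarrow T^p\quad\text{has degree one.}
\end{equation}

Let $W$ be the double of $F$, with its spin structure as the boundary of $F\times[-1,1]$. Let $f$ be a function having $0$ as a regular value, positive on the interior of one half and negative on that of the other. We may take $W$ and $f$ real analytic, since a small $C^1$ perturbation of $f$ only changes its zero set by an isotopy. Set
$$
M=W\times S^1,\qquad\maF=\maF_f,\qquad\Gamma=\pi_1M=Q\times\Z .
$$
The leaves have fundamental groups $\Lambda\times\Z$ and $Q$. Since $TM=T\maF\oplus\R$, the foliation is spin.

\subsection{Splitting of the maximal algebra}

The function $\phi$ lifts to a $\Gamma$-equivariant submersion $\widetilde\phi:\widetilde M\to\R$ on the universal cover of $M$. Here $Q$ acts trivially on $\R$ and $\Z$ acts by dilations. The fibers of $\widetilde\phi$ are connected because $\rho$ is onto, and they are simply connected except over $0$. The Hausdorff Lie groupoid
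$$
G'\;=\;\big(\widetilde M\times_{\R}\widetilde M\big)/\Gamma
$$
integrates $\maF$ and is equivalent to $\R\rtimes\Gamma$. Hence $BG'\simeq B\Gamma$, and the classifying map $M\to BG'$ is that of the universal cover.

Lifting leafwise paths defines a surjective local diffeomorphism $\pi:G\to G'$. It is bijective over $U=M\smallsetminus L_0$. Over $L_0$ it induces the map $\Lambda\times\Z\to Q\times\Z$ on isotropy groups.

\begin{proposition}\label{Splitting}
The map
$$
K_*(C^*G)\longrightarrow K_*(C^*G')\oplus K_*(C^*(\Lambda\times\Z)),
$$
given by $\pi_*$ and by restriction to $L_0$, is injective.
\end{proposition}

\begin{proof}
The homomorphism $\pi_*$ is a morphism between the exact sequences (C2) for $G$ and $G'$, and it is the identity on the ideal $C^*G_U$. So $C^*G$ is the fiber product of $C^*G'$ and $C^*G_{L_0}$ over $C^*G'_{L_0}$. The map $C^*G_{L_0}\to C^*G'_{L_0}$ is the tensor product of $C^*(\Lambda\times\Z)\to C^*(Q\times\Z)$ with the identity of the compact operators $\maK$. By Lemma \ref{Split}, it is the projection onto a direct summand, with complement
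$$
J\;=\;(1-p_N)\,C^*(\Lambda\times\Z)\otimes\maK .
$$
Therefore $C^*G\simeq C^*G'\oplus J$. The first component is $\pi_*$, and the second factors through the restriction to $L_0$.
\end{proof}

\subsection{Vanishing of the indices}

\begin{theorem}\label{Double}
For the foliation of \ref{Manifold}, the leafwise Dirac and signature operators have zero index in $K_0(C^*G)$. On the other hand, there is $u\in H^{p+1}(BG;\Q)$ with
$$
\langle \what A(T\maF)\cup c^*u,[M]\rangle\;=\;\langle L(T\maF)\cup c^*u,[M]\rangle\;=\;1 .
$$
In particular, the classes of both operators have infinite order in $K_{0,\tau}(BG)$.
\end{theorem}

\begin{proof}
The two operators have the principal symbol of $D_E$, where $E$ is respectively the trivial line bundle and the ungraded spinor bundle of $T\maF$. Since $p$ is even and $T\maF\oplus\R\simeq TW\oplus\R$, the latter is the pull-back of the spinor bundle of $W$. So in both cases $E$ extends over $F\times[-1,1]\times S^1$, and $E|_{L_0}$ extends over $V\times S^1$.

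The index of $D_E$ is constructed from a parametrix supported near the units. Thus $\pi_*$ takes it to $\Ind_{G'}(D_E)$, and restriction to $L_0$ takes it to the higher index of $D_E|_{L_0}$. By (A1), the first is the image of $[M,E]\in K_{p+1}(B\Gamma)$. This class is zero, because $M$ bounds $F\times[-1,1]\times S^1$ over $B\Gamma$. The second is zero, because $L_0$ bounds $V\times S^1$ over $B(\Lambda\times\Z)$. By Proposition \ref{Splitting}, $\Ind_G(D_E)=0$.

By Proposition \ref{BG}, $BG\simeq Y\times S^1$ with $Y=T^p\cup(B\Lambda\times[-1,1])\cup T^p$. Let $Y_-=\{f'\leq0\}$. As $\Lambda$ has cohomological dimension at most two,
$$
H^p(Y,Y_-;\Q)\;\simeq\;H^p(T^p,B\Lambda;\Q)\;\simeq\;H^p(T^p;\Q).
$$
Let $u_0\in H^p(Y;\Q)$ come from the orientation class of $T^p$. Then $\langle h^*u_0,[W]\rangle$ is the value of this class on the image of $[F,\Sigma]$ in $H_p(T^p,B\Lambda;\Q)$. The map $\Sigma\to B\Lambda$ extends over $V$, so this image is that of the fundamental class of $F\cup_\Sigma(-V)$. By \eqref{Degree}, the value is $\pm1$. Take $u=\pm\,u_0\times[d\theta]$. Since $c^*u$ has top degree, only the constant terms of $\what A$ and $L$ contribute to the pairings. Finally, $u$ pairs with the Chern character of $c_*[M,E]$ to give $\pm\operatorname{rank}E\neq0$.
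\end{proof}

\begin{remark}
Any $C^*$-norm on $C_c(G)$ which is dominated by the $L^1$-norm gives a quotient of $C^*G$. So the vanishing statements in Theorems \ref{Main} and \ref{Double} hold in all these completions. In Theorem \ref{Double} the holonomy groupoid is equivalent to $\R\rtimes\Z$, so it is Hausdorff and amenable.
\end{remark}

\appendix

\section{Domains with prescribed boundary group}\label{Domains}

\begin{proposition}\label{Domain}
Let $\Lambda$ be finitely presented, let $N$ be a finitely generated perfect normal subgroup, and let $p\geq6$. There is a compact connected smooth domain $F\subset S^p$, with connected boundary $\Sigma$ and simply connected complement, such that $\pi_1\Sigma\to\pi_1F$ is the quotient map $\Lambda\to\Lambda/N$.
\end{proposition}

Groups with property (T) are finitely generated, so this applies to the extension of Lemma \ref{Groups}. Removing a small closed disc from the complement of $F$ gives the form used in \ref{Model}.

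\begin{proof}
Let $V\subset S^p$ be a smooth regular neighbourhood of a finite $2$-complex with fundamental group $\Lambda$, and let $\Sigma=\pa V$. By general position, $\Sigma$ is connected, $\pi_1\Sigma=\pi_1V=\Lambda$, and $S^p\smallsetminus V$ is simply connected. We perform two rounds of surgery in the interior of $V$, which leave $\Sigma$ and the complement unchanged.

Represent generators $n_1,\dots,n_k$ of $N$ by disjoint circles in $\Int V$. These bound disjoint embedded discs in $S^p$, which we use to frame them. Surgery turns $S^p$ into the connected sum $S'$ of $k$ copies of $S^2\times S^{p-2}$. It turns $V$ into a domain $V'\subset S'$ with $\pi_1V'=\Lambda/N$. The $i$-th standard sphere $S^2\times\{\text{point}\}$ is the union of a disc in the complement of the tubes around the circles and of a new disc $\Delta_i\subset V'$.

Let $V^\circ\subset V'$ be $V$ with these tubes removed, so that $\pi_1V^\circ=\Lambda$. Over $V^\circ$, the universal cover $\widetilde V'$ is the connected cover with fundamental group $N$. Since $N$ is perfect, a lift of $\pa\Delta_i$ bounds a $2$-chain in this cover. Together with the lift of $\Delta_i$, this chain gives a $2$-cycle in $\widetilde V'$. By the Hurewicz theorem it is represented by a sphere. Projecting and putting in general position, we get disjoint embedded spheres $\sigma_1,\dots,\sigma_k$ in $\Int V'$.

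In homology, $\sigma_i$ differs from the $i$-th standard sphere by a $2$-cycle in the complement of the circles in $S^p$. This complement has $H_2=0$, by Alexander duality. So the two spheres are homologous in the simply connected manifold $S'$, hence homotopic. As $p\geq6$, the family $(\sigma_i)$ is then isotopic in $S'$ to the family of standard spheres. In particular the normal bundles are trivial, and their oriented framings are unique up to homotopy because $\pi_2(SO(p-2))=0$.

Therefore surgery on the $\sigma_i$ turns $S'$ back into $S^p$. It turns $V'$ into a domain $F$ with boundary $\Sigma$. Surgery on $2$-spheres in dimension $p\geq6$ does not change the fundamental group, so $\pi_1\Sigma\to\pi_1F$ is $\Lambda\to\Lambda/N$.
\end{proof}

\end{document}
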